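\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathbb F_\beta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\OP}{O_{\mathbb P}}
\newcommand{\dg}{\dagger}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\diag}{diag}

\title{Stability and Lyapunov exponents for long products\\ of non-Gaussian random matrices}
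\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove local universality for products of $n$ random matrices of dimension $N$ with independent entries. For $n\asymp N$ we find the joint limit of the largest singular values and the largest eigenvalues in all three Dyson classes. For a fixed law of the entries, this limit is attained if and only if $\P[|x|>t]=o(t^{-3})$. For $N\ll n\ll N^3$ and bounded fourth moments, the leading exponents and their phases behave as in Ipsen's theorem for Gaussian matrices of fixed dimension. For $n\asymp N$ and real or complex entries with all moments, we also prove universality of the singular values in the bulk, up to an explicit shift proportional to the fourth cumulant.
\end{abstract}

The growth of a product $Y_n=X_n\cdots X_1$ of independent random matrices can be measured by its singular values $\sigma_1\geq\cdots\geq\sigma_N$ or by its eigenvalues, ordered as $|z_1|\geq\cdots\geq|z_N|$. The finite-time Lyapunov exponents, stability exponents and phases are
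\[
\lambda_k:=\frac{\log\sigma_k}{n},\qquad \zeta_k:=\frac{\log|z_k|}{n},\qquad \theta_k:=\arg z_k .
\]

Let us first recall the Gaussian picture. Building on~\cite{ABK14}, Ipsen~\cite[section 5.1]{Ipsen} considered real, complex and quaternionic ($\beta=1,2,4$) induced Ginibre matrices with $N$ fixed and $n\to\infty$. He showed that the stability exponents become independent Gaussians, with means and variances given by digamma and trigamma functions, and that the phases become independent with density
\[
K^{1}(\theta)=\frac{\delta(\theta)+\delta(\theta-\pi)}2,\qquad K^{2}(\theta)=\frac1{2\pi},\qquad K^{4}(\theta)=\frac{2\sin^2\theta}{\pi}\,1_{0\leq\theta\leq\pi}.
\]
For $\beta=2$ he obtained the same Gaussians for the Lyapunov exponents. The proofs start from exact joint densities. Double scaling limits and non-Gaussian entries were left as open problems.

The double scaling limit has since been worked out for complex Ginibre matrices; see~\cite{ABK19,ABK20,LWW} for singular values and~\cite{LW,MM} for eigenvalues. The Gaussian fluctuations survive for $n\gg N$, and new local statistics appear for $n\asymp N$. For real Ginibre matrices, the Gaussian regime of the leading Lyapunov exponents is treated in~\cite{HP}, and the real eigenvalues at $n\asymp N$ are counted in~\cite{AB}. Ahn~\cite{Ahn} proved that the critical law of the largest singular values is universal among complex right unitarily invariant factors and identified it with the edge of Brownian motion on $\mathrm{GL}(N,\mathbb C)$; this limit is studied further in~\cite{AM}. He conjectured that matrices with independent complex entries have the same statistics, both at the edge and in the bulk. He also predicted analogous limits for $\beta=1,4$, where only tightness was available even for the solvable models~\cite[section 1.4]{Ahn}.

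For independent non-Gaussian entries and $n,N\to\infty$, the closest results that we know are the log-normal law for the image of a single vector~\cite{HN} and the universality of the macroscopic density~\cite{HJ}. The latter paper lists local universality as open. We are thus led to ask: \emph{Do the local statistics of a long product depend on the law of the entries?}

Our answers are stated in section~\ref{sec:results}. Section~\ref{sec:small} reduces questions about a large matrix to questions about products of matrices of fixed size. The edge is treated in section~\ref{sec:edge} and the bulk in section~\ref{sec:bulk}. Section~\ref{sec:discuss} describes what remains open.

\section{Exponents at large matrix dimension}\label{sec:results}

Let $\F=\mathbb R,\mathbb C,\mathbb H$ for $\beta=1,2,4$. We call an $\F$-valued random variable \emph{standardised} if, as a vector in $\mathbb R^\beta$, it has mean zero and covariance $\beta^{-1}$ times the identity. Unless stated otherwise, a Gaussian vector or matrix has independent standardised Gaussian entries. For $\beta=4$, degenerate pairs of singular values or Hermitian eigenvalues are counted once, also in traces, and we keep one member of each conjugate pair of eigenvalues, with $\theta_k\in[0,\pi]$.

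\begin{definition}
Let $N_t=N+\nu_t$ with integers $\nu_t\geq0$ and $\nu_0=0$. For $t=1,\ldots,n$, let $X_t$ be an $N_t\times N_{t-1}$ matrix with entries $x^t_{ij}/\sqrt{N_t}$, where all the $x^t_{ij}$ are independent and standardised. Their laws need not be identical, and all data may depend on $N$. We set
\begin{gather*}
\tau_N:=\sum_{t=1}^n\frac1{N_t},\qquad \kappa:=\max\Big\{3,\max_{t,i,j}\E|x_{ij}^t|^4\Big\},\\
\mu_k:=\frac1{2n}\sum_{t=1}^n\Big[\log\frac2{\beta N_t}+\psi\Big(\frac{\beta(N_t-k+1)}2\Big)\Big],\qquad
s_k^2:=\frac1{4n}\sum_{t=1}^n\psi'\Big(\frac{\beta(N_t-k+1)}2\Big),
\end{gather*}
where $\psi$ is the digamma function. Statements about eigenvalues assume $\nu_n=0$.
\end{definition}

The limits are described by Brownian motion on $\mathrm{GL}(m,\F)$, which we normalise by the It\^o equation
\begin{equation}\label{BM}
dB_s=\frac1{\sqrt2}\,d\Xi_s\,B_s-\frac m4B_s\,ds,\qquad B_0=1 .
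\end{equation}
Here the entries of $\Xi$ are independent $\F$-valued Brownian motions, standardised at time one. With this drift, $B_s^\dg B_s$ is a martingale.

\begin{theorem}[Edge]\label{thm:edge}
Let $\beta\in\{1,2,4\}$ and let $N\to\infty$ with
\begin{equation}\label{hyp}
\kappa\sqrt{\tau_N}=o(N).
\end{equation}

(i) Suppose that $\tau_N\to\tau\in(0,\infty)$. Then $(\sigma_j/\sqrt N)_{j\geq1}$, padded with zeros, converges in law in $\ell^1$ to a strictly positive sequence $a(\tau)=(a_j)_{j\geq1}$. This sequence is also the limit, in finite-dimensional distributions, of the singular values of $B_\tau/\sqrt m$ as $m\to\infty$. Jointly with the singular values, the eigenvalues of $Y_n$ converge as a point process on $\mathbb C\setminus\{0\}$ to those of the Hilbert--Schmidt operator
\begin{equation}\label{operator}
\big[\sqrt{a_i}\,\cG_{ij}\sqrt{a_j}\,\big]_{i,j\geq1},
\end{equation}
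where $\cG$ is an infinite Gaussian matrix independent of $a$.

(ii) Suppose that $\tau_N\to\infty$, and fix $k$. Then
\[
\frac{\sqrt n}{s_j}\Big(\lambda_j-\mu_j-\frac{\log N}{2n}\Big),\qquad j=1,\ldots,k,
\]
converge in law to independent standard normal variables. The differences $n(\lambda_j-\zeta_j)-\frac12\log N$ are tight, so $\sqrt n(\zeta_j-\mu_j)/s_j$ converge to the same normal variables. The phases $\theta_1,\ldots,\theta_k$ become independent of these and of each other, with density $K^\beta$.
\end{theorem}

\begin{corollary}
In case (ii) with $\beta=1$, the eigenvalues $z_1,\ldots,z_k$ are real with probability tending to one.
\end{corollary}

\begin{proof}
For fixed $j$, the expansion of the digamma function gives
\begin{equation}\label{meanvar}
n\mu_j\sim-\frac{\tau_N}2\Big(j-1+\frac1\beta\Big),\qquad ns_j^2\sim\frac{\tau_N}{2\beta}.
\end{equation}
Thus $|z_{j+1}/z_j|\to0$ in probability, whereas a non-real eigenvalue has the same modulus as its conjugate.
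\end{proof}

For square factors with bounded fourth moments, \eqref{hyp} reads $n=o(N^3)$. For square factors and $n\asymp N$ it reads $\kappa=o(N)$. This allows sparse sign matrices whose mean number of non-zero entries per row diverges arbitrarily slowly. For a fixed law we can give the exact condition.

\begin{proposition}[Tail condition]\label{prop:tail}
Let the factors be square, let $n/N\to\tau\in(0,\infty)$, and let the $x^t_{ij}$ be copies of one standardised variable $x$ which does not depend on $N$. If
\begin{equation}\label{tailcond}
\lim_{t\to\infty}t^3\,\P[|x|>t]=0,
\end{equation}
then the conclusions of theorem~\ref{thm:edge}(i) hold. If~\eqref{tailcond} fails, then $(\sigma_j/\sqrt N)_j$ does not converge to $a(\tau)$ in finite-dimensional distributions.
\end{proposition}

For the Tracy--Widom law of a single matrix, the corresponding condition has $t^4$ in place of $t^3$~\cite{LY,DY}.

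\begin{theorem}[Bulk]\label{thm:bulk}
Let $\beta\in\{1,2\}$, let the factors be square, and let the $x^t_{ij}$ be copies of a fixed standardised variable $x$ with all moments finite. Write $\chi:=\E|x|^4-1-2/\beta$ for its fourth cumulant. Suppose that $n/N\to\tau\in(0,\infty)$ and $l/N\to\alpha\in(0,1)$, and set $\tau':=\tau/(1-\alpha)$. Then
\[
\Big(n(\lambda_{l+i}-\mu_l)-\frac12\log\frac{1-\alpha}{\alpha}+\frac{\chi\alpha\tau}2\Big)_{i\in\mathbb Z}
\]
converges in finite-dimensional distributions. The limit depends only on $\beta$ and $\tau'$. It is the limit in the same sense, as $j\to\infty$, of
\begin{equation}\label{bulklimit}
\Big(-\log a_{j+1-i}(\tau')-\frac12\log j-\frac{\tau'}2\Big(j+\frac1\beta\Big)\Big)_{i\in\mathbb Z}.
\end{equation}
\end{theorem}

\begin{remark}
Both theorems include Ginibre matrices, so for $\beta=2$ the limits are the critical processes of~\cite{ABK19,ABK20,LWW,LW}. At a fixed time, this proves Ahn's conjecture at the edge and, for entries with all moments, in the bulk, where the centring must be corrected by the fourth cumulant. Theorem~\ref{thm:edge}(i) also establishes the predicted edge limits for $\beta=1,4$.
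\end{remark}

Below, $C$ is a constant which may depend on the fixed integers $m$ and $k$, and $\OP$ denotes boundedness in probability. For a Hermitian matrix $A$, we write $\Lambda_j(A)$ for the $j$-th largest eigenvalue and $\Det A$ for the product of the eigenvalues. An isometry is a matrix $U$ with $U^\dg U=1$.

\section{From large matrices to small matrices}\label{sec:small}

\subsection{Gaussian projections}

The largest eigenvalues of a large positive matrix can be recovered from a random corner of fixed size. This idea underlies the classification of ergodic matrix ensembles by Olshanski and Vershik~\cite{OV}, and we need a quantitative form of it. Given a square summable sequence $d_1\geq d_2\geq\cdots\geq0$ and Gaussian row vectors $g_j\in\F^m$, independent of each other and of $d$, let
\begin{equation}\label{Gamma}
\Gamma:=\sum_jd_j^2\,g_j^\dg g_j,\qquad \omega_k:=\sum_{j\geq k}d_j^2 .
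\end{equation}
The $k$-th \emph{pivot} $\rho_k$ of $\Gamma$ is the minimum of $c^\dg\Gamma c$ over vectors with $c_k=1$ and $c_{k+1}=\cdots=c_m=0$. If $\Gamma=R^\dg R$ with $R$ invertible and upper-triangular, then $\rho_k=|R_{kk}|^2$.

\begin{lemma}\label{lem:proj}
Let $d$ be deterministic.

(a) Both $\sup_j|\Lambda_j(\Gamma)/m-d_j^2|$ and $|\tr\Gamma/m-\omega_1|$ have mean at most $\omega_1\sqrt{2/m}$.

(b) $\P[\,\omega_k/L\leq\rho_k\leq Lk\,\omega_k]\to1$ as $L\to\infty$, uniformly in $d$, $m$ and $k\leq m$.
\end{lemma}

\begin{proof}
Let $G$ have rows $g_j$ and let $D=\diag(d_j)$. The non-zero eigenvalues of $\Gamma/m$ are those of $D^2+D(GG^\dg/m-1)D$, and the entries of $GG^\dg/m-1$ have second moments at most $2/m$. Part (a) follows from Weyl's inequality, with the operator norm bounded by the Hilbert--Schmidt norm.

For (b), write $\rho_k=|PD\gamma|^2$. Here $\gamma$ is the $k$-th column of $G$, and $P$ projects onto the orthogonal complement of the first $k-1$ columns of $DG$. Given $P$, this is a non-negative Gaussian quadratic form with mean $\tr DPD\geq\omega_k$. Such a form $Q$ with mean one satisfies $\E e^{-LQ}\leq(1+2L)^{-1/2}$, which gives the lower bound.

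For the upper bound we argue as in~\cite{HMT}. Let $c\in\F^k$ be a unit vector annihilated by $g_1,\ldots,g_{k-1}$. Then $\rho_k\leq|c_k|^{-2}\sum_{j\geq k}d_j^2|g_jc|^2$, and the sum has mean $\omega_k$. The direction of $c$ is uniformly distributed, so $|c_k|^{-2}/k$ is tight uniformly in $k$.
\end{proof}

We use the following \emph{approximation principle} twice. Suppose that random vectors $\xi_{N,j}$ converge in law to $\eta_j$ as $N\to\infty$, and that $\lim_j\limsup_N\P[|\xi_N-\xi_{N,j}|>\epsilon]=0$ for every $\epsilon>0$. Then the laws of $\eta_j$ form a Cauchy sequence in the Prokhorov metric. Hence they converge, and $\xi_N$ has the same limit.

\begin{lemma}\label{lem:recover}
Let $d=d^{(N)}$ be random. Suppose that, for every $m$, the eigenvalues of $\Gamma$ converge in law to those of $B_\tau^\dg B_\tau$. Then $(\omega_1,d_1^2,d_2^2,\ldots)$ converges in finite-dimensional distributions to a limit $(\omega_*,a_1^2,a_2^2,\ldots)$. The trace and the eigenvalues of $B_\tau^\dg B_\tau/m$ have the same limit as $m\to\infty$.
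\end{lemma}

\begin{proof}
For $m=32$, lemma~\ref{lem:proj}(a) gives $\P[\omega_1>2L]\leq2\P[\tr\Gamma/m>L]$, so $\omega_1$ is tight. Now combine lemma~\ref{lem:proj}(a) for $m\to\infty$ with the approximation principle.
\end{proof}

\subsection{Products of matrices close to the identity}

For a random $m\times m$ Hermitian matrix $W$ and $\delta>0$, let
\[
\cE(W,\delta):=\sup_\phi\Big|\E\phi(W)-\phi(1)-\frac\delta2\,\E\,\phi''(1)[g^\dg g-1,g^\dg g-1]\Big| .
\]
Here $g$ is a Gaussian row vector, and $\phi$ runs over functions on the Hermitian matrices whose derivatives of orders $0,\ldots,3$ are bounded by one.

Suppose that $\E W=1$ and $W=1+\sqrt\delta\,\Delta+O(\delta)$ in $L^3$, where $\Delta$ is centred, bounded in $L^3$, and has the covariance of $g^\dg g$. Then Taylor's formula gives
\begin{equation}\label{gaussstep}
\cE(W,\delta)=O(\delta^{3/2}).
\end{equation}
This applies to a Wishart matrix with $1/\delta+O(1)$ degrees of freedom and to its inverse, each normalised to have mean one. It also applies to $B_\delta^\dg B_\delta$, with $\Delta=(\Xi_\delta+\Xi_\delta^\dg)/\sqrt{2\delta}$.

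The next lemma is a diffusion approximation of a familiar kind; for Gram matrices of Gaussian products compare~\cite{LNR}.

\begin{lemma}\label{lem:diffusion}
Fix $m$. Let $R_1,\ldots,R_n$ be $m\times m$ matrices adapted to a filtration. Let $\delta_t>0$ be deterministic with $\max_t\delta_t\to0$ and $\sum_t\delta_t\to\tau$. Let $\cE_t$ be $\cE(R_t^\dg R_t,\delta_t)$, computed conditionally on the past at time $t-1$. If $\sum_t\E\,\cE_t\to0$, then the singular values of $R_n\cdots R_1$ converge in law to those of $B_\tau$.
\end{lemma}

\begin{proof}
Let $F$ be a smooth, compactly supported function on the Hermitian matrices which is invariant under unitary conjugation. Set $\Phi_s(Z):=\E F(Z^\dg B_s^\dg B_sZ)$. The law of $B_s$ is invariant under unitary conjugation, and $ZZ^\dg$ is conjugate to $Z^\dg Z$. Therefore $\Phi_s(Z)=\E F(B_sZZ^\dg B_s^\dg)=\E F(B_sZ^\dg ZB_s^\dg)$, and
\[
\Phi_s(RZ)=\phi(R^\dg R),\qquad\text{where}\quad\phi(W):=\E F(L^\dg WL),\quad L:=ZB_s^\dg .
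\]
Since $B$ has independent increments, we also have $\Phi_{s+\delta}(Z)=\E\phi(B_\delta^\dg B_\delta)$.

The function $\phi$ is bounded. On the ball $\|W-1\|\leq1/2$, the matrix $L^\dg WL$ lies in the support of $F$ only if $\|L\|\leq C$. The first three derivatives of $\phi$ are thus bounded on this ball, uniformly in $Z$ and $s$. Let $\vartheta$ be a smooth cut-off supported in the ball and equal to one near the identity. By definition of $\cE$ we have $\E[1-\vartheta(W)]\leq C\cE(W,\delta)$. Splitting $\phi=\phi\vartheta+\phi(1-\vartheta)$ and using~\eqref{gaussstep}, we get
\[
\big|\E\Phi_s(R_t\cdots R_1)-\E\Phi_{s+\delta_t}(R_{t-1}\cdots R_1)\big|\leq C(\E\,\cE_t+\delta_t^{3/2}).
\]
Take $s=\delta_{t+1}+\cdots+\delta_n$ and sum over $t$.
\end{proof}

\section{Exponents at the edge}\label{sec:edge}

\subsection{A single factor}

For an isometry $U$ with $m$ columns and rows $u_j$, we measure localisation by $q(U):=\sum_j|u_j|^4\leq m$.

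\begin{lemma}\label{lem:one}
Let $U$ be a deterministic $N_{t-1}\times m$ isometry with $q=q(U)$, and let $W=U^\dg X_t^\dg X_tU$. Let $W^\circ$ be the Wishart matrix obtained when the entries are Gaussian. Then
\begin{align}
|\E\phi(W)-\E\phi(W^\circ)|&\leq C(\|\phi''\|_\infty+\|\phi'''\|_\infty)\big(\kappa q/N_t+N_t^{-3}\big),\label{compare}\\
\P[\Lambda_m(W)<1/2]&\leq C(1+\kappa^3q)N_t^{-3},\label{lower}\\
\E\Det W&=\prod_{j=0}^{m-1}(1-j/N_t).\label{det}
\end{align}
The last identity requires only second moments.
\end{lemma}

\begin{proof}
We have $W=N_t^{-1}\sum_i\xi_i^\dg\xi_i$ with independent rows $\xi_i=\sum_jx_{ij}u_j$. They satisfy $\E\xi_i^\dg\xi_i=1$ and
\begin{equation}\label{fourth}
\E|\xi_i|^4\leq\tilde\kappa:=3m^2+\kappa q .
\end{equation}
This bound persists if entries are omitted or replaced by Gaussians.

For~\eqref{compare} we use Lindeberg's method, as in~\cite{Cha}, and replace one entry $x=x_{ij}$ at a time. Assume that $\|\phi''\|_\infty+\|\phi'''\|_\infty\leq1$. Write $\xi_i=\xi'+xu_j$ and $W=W_0+\Delta_1+\Delta_2$, where $W_0$ does not involve $x$ and
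\[
\Delta_1=(\xi'^\dg xu_j+u_j^\dg\bar x\xi')/N_t,\qquad\Delta_2=|x|^2u_j^\dg u_j/N_t .
\]
Expanding first in $\Delta_2$ and then in $\Delta_1$, with derivatives taken at $W_0$, gives
\[
\phi(W)=\phi(W_0)+\phi'[\Delta_1+\Delta_2]+\tfrac12\phi''[\Delta_1,\Delta_1]+\phi''[\Delta_1,\Delta_2]+O\big(\|\Delta_1\|^3+\|\Delta_1\|^2\|\Delta_2\|+\|\Delta_2\|^2\big).
\]
The first three terms have degree at most two in $x$, so the replacement does not change their means. In the fourth term we move the base point to $W_0-\xi'^\dg\xi'/N_t$, at a cost $O(|\xi'|^3|x|^3|u_j|^3/N_t^3)$. The resulting term has mean zero, because it is linear in the centred vector $\xi'$, which is independent of $x$ and of the new base point.

Since $\E|\xi'|^3\,\E|x|^3\leq\sqrt{m\tilde\kappa\kappa}$, one replacement costs at most
$C(\kappa|u_j|^4N_t^{-2}+\sqrt{\tilde\kappa\kappa}\,|u_j|^3N_t^{-3})$.
We sum over $i$ and $j$. The inequalities $\sum_j|u_j|^3\leq\sqrt{mq}$ and $\sqrt{\kappa q}/N_t^2\leq\kappa q/N_t+N_t^{-3}$ then give~\eqref{compare}.

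For~\eqref{lower}, discard the rows with $|\xi_i|^2>4\tilde\kappa$. This decreases $W$, and by~\eqref{fourth} the mean remains at least $3/4$. Bernstein's inequality for each matrix entry bounds the probability by $C\exp(-N_t/C\tilde\kappa)\leq C(\tilde\kappa/N_t)^3$. Finally, $\tilde\kappa^3\leq C(1+\kappa^3q)$ since $q\leq m$.

For $A>0$ we have $\Det(A+\xi^\dg\xi)=(1+\xi A^{-1}\xi^\dg)\Det A$. Thus $\Det W$ is a polynomial of degree at most two in each row, and its mean equals that of $\Det W^\circ$. This is the well-known identity~\eqref{det}, which is also used in~\cite{HJ}.
\end{proof}

\subsection{Lyapunov exponents}\label{sec:lyap}

As in the method of Cohen and Newman~\cite{CN}, we follow a frame through the product. Let $G$ be an independent $N\times m$ Gaussian matrix, and form the QR decompositions
\begin{equation}\label{QR}
G/\sqrt N=U_0R_0,\qquad X_tU_{t-1}=U_tR_t .
\end{equation}
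Here $U_t$ is an isometry and $R_t$ is upper-triangular with non-negative diagonal. We write $W_t=R_t^\dg R_t$ and $q_t=q(U_t)$. The matrix
\[
\Gamma_n:=G^\dg Y_n^\dg Y_nG/N=(R_n\cdots R_0)^\dg(R_n\cdots R_0)
\]
has the form~\eqref{Gamma} with $d_j=\sigma_j/\sqrt N$. Without isotropy the $R_t$ are not independent, and we must show that the frames stay delocalised.

\begin{lemma}\label{lem:apriori}
For standardised entries and all $k\geq1$,
\begin{equation}\label{tailbound}
\E d_k\leq e^{-\tau_N(k-1)/4}.
\end{equation}
If $\kappa=o(N)$, then $\E q_t\leq C/N$ uniformly in $t$.
\end{lemma}

\begin{proof}
Take $m=k\leq N$. By~\eqref{det}, $\E\Det\Gamma_n\leq e^{-\tau_Nk(k-1)/2}$. Keeping only the first $k$ terms in~\eqref{Gamma} gives $\E\Det\Gamma_n\geq k!\,\E[d_1^2\cdots d_k^2]\geq\E d_k^{2k}$. This proves~\eqref{tailbound}.

The frame $U_0$ is Haar distributed, so $\E q_0\leq C/N$. If $W_t\geq1/2$, then $q_t\leq4N_t^{-2}\sum_i|\xi_i|^4$; otherwise $q_t\leq m$. For large $N$, \eqref{lower} and~\eqref{fourth} therefore give $\E q_t\leq C/N+\frac12\E q_{t-1}$.
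\end{proof}

In the Gaussian case, the variables $(R_t)_{kk}^2$ are independent and gamma distributed with shape $\beta(N_t-k+1)/2$ and scale $2/\beta N_t$ (Bartlett's decomposition). The sums $\sum_{t=1}^n\log(R_t)_{kk}$, $k\leq m$, are then independent, with means $n\mu_k$ and variances $ns_k^2$. They are asymptotically normal by Lyapunov's central limit theorem.

\begin{proof}[Proof of theorem~\ref{thm:edge} for singular values]
\emph{(i) Critical case.} By~\eqref{gaussstep}, \eqref{compare} and lemma~\ref{lem:apriori}, the choice $\delta_t=1/N_t$ gives
\[
\sum_t\E\,\cE_t\leq C\tau_N(\kappa/N+N^{-1/2})\to0 .
\]
Since $R_0\to1$ in probability, lemma~\ref{lem:diffusion} shows that the eigenvalues of $\Gamma_n$ converge in law to those of $B_\tau^\dg B_\tau$. Lemma~\ref{lem:recover} gives convergence of $(d_j)$ to $a(\tau)$ in finite-dimensional distributions, and~\eqref{tailbound} upgrades this to convergence in $\ell^1$.

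Consequently $\Gamma_n$ converges in law to $\sum_ja_j^2g_j^\dg g_j$. This matrix has the spectrum of $B_\tau^\dg B_\tau$ in law, so it is invertible for every $m$. Hence all $a_j$ are positive.

\emph{(ii) Gaussian fluctuations.} Let $\ell$ be a smooth function on $\mathbb R$ which equals the logarithm on $[1/2,\infty)$ and is constant on $(-\infty,0]$. With $W_{[k]}$ denoting the upper-left $k\times k$ corner, set
\[
\phi_k(W):=\tfrac12\tr\ell(W_{[k]})-\tfrac12\tr\ell(W_{[k-1]}).
\]
The first three derivatives of $\phi_k$ are bounded, since they are given by divided differences of $\ell'$. If $W_t\geq1/2$, then $\phi_k(W_t)=\log(R_t)_{kk}$. By~\eqref{lower} and lemma~\ref{lem:apriori}, this holds for all $t\geq1$ outside an event of probability $C\tau_N(N^{-2}+\kappa^3N^{-3})\to0$.

For fixed real $c_k$, apply~\eqref{compare} to the function $\exp[\mathrm i\sum_kc_k\phi_k(W)/(\sqrt n\,s_k)]$. It has modulus one, and its second and third derivatives are $O(\tau_N^{-1/2})$. We replace $W_n,W_{n-1},\ldots,W_1$ successively by independent Wishart matrices. The joint characteristic function of the normalised sums $\sum_t\phi_k(W_t)/(\sqrt n\,s_k)$ changes by at most
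\[
\frac C{\sqrt{\tau_N}}\sum_t\Big(\frac\kappa{NN_t}+\frac1{N_t^3}\Big)\leq\frac{C\kappa\sqrt{\tau_N}}N\to0 .
\]
Thus, for the pivots of $\Gamma_n$, the variables $(\frac12\log\rho_k-n\mu_k)/(\sqrt n\,s_k)$ converge to independent standard normal variables.

By~\eqref{meanvar}, $\rho_{k+1}/\rho_k\to0$ in probability. Lemma~\ref{lem:proj}(b) then gives $\omega_{k+1}/\omega_k\to0$, hence $d_k^2/\omega_k\to1$ and
\begin{equation}\label{dpivot}
\log d_k=\tfrac12\log\rho_k+\OP(1).
\end{equation}
Since $\log d_k=n\lambda_k-\frac12\log N$ and $ns_k^2\to\infty$, the claim follows.
\end{proof}

We record three consequences for later use. First, in case (ii),
\begin{equation}\label{separate}
\sum_{j>k}d_j/d_k\to0\quad\text{in probability}.
\end{equation}
Indeed, each term tends to zero, and $d_k\geq e^{-k\tau_N}$ with probability tending to one, while $\E\sum_{j>4k+4}d_j\leq Ce^{-(k+1)\tau_N}$ by~\eqref{tailbound}.

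Second, case (i) shows that $\omega_*=\sum_ja_j^2$. By Scheff\'e's lemma, the convergence of $(d_j^2)$ in lemma~\ref{lem:recover} therefore always holds in $\ell^1$.

Third, case (i) for Gaussian factors shows that the logarithm of the $k$-th pivot of $\sum_ja_j^2g_j^\dg g_j$ is normal, with mean $-\tau(k-1+1/\beta)$ and variance $2\tau/\beta$. By lemma~\ref{lem:proj}(b),
\begin{equation}\label{deep}
\log\sum_{j\geq k}a_j(\tau)^2=-\tau k+\OP(\log k),\qquad k\to\infty.
\end{equation}

\subsection{Stability exponents}

Reddy~\cite{Reddy} passed from singular values to eigenvalues for isotropic matrices of fixed dimension. Here the last factor takes the place of isotropy. Write the singular value decomposition $Y_{n-1}=\sqrt N\,\widetilde UDV^\dg$, where $V$ is unitary and $\widetilde U$ is an isometry. In this subsection $D=\diag(d_j)$ refers to $Y_{n-1}$, to which section~\ref{sec:lyap} applies as well. The matrix $Y_n$ is similar to $MD$, where
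\[
M:=\sqrt N\,V^\dg X_n\widetilde U .
\]
Given $X_1,\ldots,X_{n-1}$, the entries of $M$ are standardised. If $X_n$ is Gaussian, then so is $M$.

\begin{lemma}\label{lem:corner}
In both cases of theorem~\ref{thm:edge}, the conditional law of $M_{[k]}$ given $X_1,\ldots,X_{n-1}$ converges in probability to the law of $\cG_{[k]}$.
\end{lemma}

\begin{proof}
Let $b\leq k$ and $m\geq2k+2$. Let $\tilde u_b$ be the $b$-th column of $\widetilde U$, and let $u_b'$ be its projection onto the range of $U_{n-1}$. If $g_j$ are the rows of $V^\dg G$, then this range contains $\sum_j\tilde u_jd_j(g_jc)$ for every $c\in\F^m$.

Take the shortest $c$ with $g_jc=\delta_{jb}$ for $j\leq b$. Then $|c|^{-1}$ is the distance from $g_b$ to the span of $g_1,\ldots,g_{b-1}$, so $\E|c|^2=(m-b+1-2/\beta)^{-1}\leq2/m$. Moreover, $c$ is independent of the $g_j$ with $j>b$. Hence
\[
\E\big[|\tilde u_b-u'_b|^2\,\big|\,X_1,\ldots,X_{n-1}\big]\leq\frac2m\,\frac{\omega_{b+1}}{d_b^2},
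\]
and the last ratio is tight in both cases.

Consider the conditional characteristic function of $M_{[k]}$ at a fixed argument. Replacing each $\tilde u_b$ by $u_b'$ changes it by at most a constant, independent of $m$, times $\sum_b|\tilde u_b-u_b'|$. The same is true for Gaussian $X_n$. The $j$-th coordinate of $u_b'$ is bounded by the length of the $j$-th row of $U_{n-1}$. After this replacement, Lindeberg's method therefore lets us make $X_n$ Gaussian at a cost $C\sqrt{\kappa q_{n-1}}$, which tends to zero in probability. Let $N\to\infty$ and then $m\to\infty$.
\end{proof}

We locate the eigenvalues through convergence of a characteristic polynomial, in the spirit of~\cite{BCG}. Recall that the regularised determinant $\det_2(1+T)$ equals $\det(1+T)e^{-\tr T}$ for matrices and is continuous in the Hilbert--Schmidt norm, uniformly on bounded sets. The zeros of $w\mapsto\det_2(1-wT)$ are the reciprocals of the non-zero eigenvalues of $T$, with multiplicity~\cite[chapter 9]{Simon}. For $\beta=4$ we apply this to the complex representation, in which all zeros come in conjugate pairs.

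\begin{proof}[Proof of theorem~\ref{thm:edge} for eigenvalues]
\emph{(i) Critical case.} The matrix $T=D^{1/2}MD^{1/2}$ has the eigenvalues of $Y_n$. Padding with zeros, we have
\begin{equation}\label{HS}
\E\big[\|T-T_{[k]}\|_{\rm HS}^2\,\big|\,D\big]\leq2\sum_{i\geq1}d_i\sum_{j>k}d_j .
\end{equation}
By lemma~\ref{lem:corner}, the pair $(d,T)$ thus converges in law, in the $\ell^1$ and Hilbert--Schmidt norms, to the pair formed by $a$ and~\eqref{operator}. Skorokhod's representation and Hurwitz's theorem for $\det_2(1-wT)$ give convergence of the eigenvalues.

The entries of $\widetilde U^\dg X_n^\dg X_n\widetilde U-1$ have conditional second moments at most $(3+\kappa)/N$. Exactly as in lemma~\ref{lem:proj}(a), this gives $\sup_j|\sigma_j(Y_n)^2/N-d_j^2|\to0$ in probability. The convergence is therefore joint with the singular values of $Y_n$.

\emph{(ii) Gaussian fluctuations.} Write $D/d_k=D_-^{-1}D_+$, where
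\[
D_-=\diag(\min\{1,d_k/d_j\}),\qquad D_+=\diag(\min\{1,d_j/d_k\}).
\]
The zeros of $w\mapsto\det_2(D_--wD_+^{1/2}MD_+^{1/2})$ are the numbers $d_k/z_j$ with $z_j\neq0$. By~\eqref{separate}, $D_--1$ tends to minus the projection onto the first $k-1$ coordinates. By~\eqref{separate}, lemma~\ref{lem:corner} and~\eqref{HS} with $D_+$ in place of $D$, the matrix $D_+^{1/2}MD_+^{1/2}$ tends in law to $\cG_{[k]}$ padded with zeros.

Let $p_k\in\F\setminus\{0\}$ be the Schur complement of $\cG_{[k-1]}$ in $\cG_{[k]}$. For $\beta=1,2$, the limiting determinant is $w^{k-1}(1-wp_k)$ times a function without zeros. By Hurwitz's theorem, $k-1$ of the ratios $z_j/d_k$ tend to infinity, one tends to $p_k$, and the others tend to zero. Hence $z_k/d_k\to p_k$ in law, jointly for finitely many $k$. For $\beta=4$ the same holds with $p_k$ replaced by its eigenvalue $\operatorname{Re}p_k+\mathrm i|\operatorname{Im}p_k|$. By lemma~\ref{lem:corner}, these ratios are asymptotically independent of the normalised variables $\log d_j$.

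In particular, $\log|z_k|=\log d_k+\OP(1)$. The $k$-th pivots of $\Gamma_n$ and $\Gamma_{n-1}$ differ by the factor $(R_n)_{kk}^2$, which tends to one in probability. Applying~\eqref{dpivot} to both products gives $\log|z_k|=\log(\sigma_k(Y_n)/\sqrt N)+\OP(1)$, as claimed.

Finally, multiplying the rows of $\cG$ from the left by unit scalars $u_j$ preserves its law and maps $p_j$ to $u_jp_j$. The directions $p_j/|p_j|$ are thus independent and uniform on the unit sphere of $\F$. The argument of a uniform point on this sphere (the polar angle for $\beta=4$) has density $K^\beta$.
\end{proof}

\subsection{The tail condition}

\begin{proof}[Proof of proposition~\ref{prop:tail}]
\emph{(i) Sufficiency.} Condition~\eqref{tailcond} gives $\E[|x|^4;|x|\leq N]=o(N)$ and
\[
\epsilon_N:=N\,\E[|x|^2;|x|>N]+1/N\to0 .
\]
Let $A$ be the union of $\{|x|>N\}$ and an independent event of probability $\epsilon_NN^{-3}$. On $A$, replace $x$ by an independent normal vector in $\mathbb R^\beta$ with the mean and covariance that $x$ has conditionally on $A$. The new variable is standardised, and $A$ contributes at most
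\[
3\,\E[|x|^2;A]^2/\P[A]\leq12\,\epsilon_NN
\]
to its fourth moment. Hence theorem~\ref{thm:edge}(i) applies to the modified product. Since $nN^2\P[A]\to0$, the two products coincide with probability tending to one.

\emph{(ii) Necessity.} Suppose that the singular values converge to $a(\tau)$. By~\eqref{tailbound} they converge in $\ell^1$, so for $m=1$ the variable $\Gamma_n$ converges in law to the log-normal variable $|B_\tau|^2$. As $\E\Gamma_n=1$, we get $\E\Gamma_n^{1/2}\to e^{-\tau/4\beta}$. On the other hand, $\E\Gamma_n^{1/2}\leq(\E|X_1u|)^n$, where $u$ maximises $\E|X_1u|$ among unit vectors. Therefore
\begin{equation}\label{contra}
\limsup_NN(1-\E|X_1u|)\leq\frac1{4\beta}.
\end{equation}

Assume that $N^3\P[|x|>N]\geq c>0$ along a subsequence. Let $\xi=\sum_jx_ju_j$ and $\Theta(y)=e^{-y}-1+y$. We use the identities $\sqrt y=(4\pi)^{-1/2}\int_0^\infty(1-e^{-wy})w^{-3/2}dw$ and $\E e^{-w|X_1u|^2}=(\E e^{-w|\xi|^2/N})^N$. Since $\E e^{-w|\xi|^2/N}\geq e^{-w/N}$, convexity of the $N$-th power gives
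\begin{equation}\label{laplace}
N(1-\E|X_1u|)\geq\frac1{\sqrt{4\pi}}\int_0^\infty N^2\big[\E\Theta(w|\xi|^2/N)-\Theta(w/N)\big]e^{-w}w^{-3/2}\,dw,
\end{equation}
with a non-negative integrand. We split the expectation at $|\xi|^2=N/8$.

Pass to a further subsequence along which $\xi$ converges in law to $\xi_\infty$ and the largest coordinate of $u$ converges. If this coordinate tends to zero, then $\xi_\infty$ is Gaussian and $\E|\xi_\infty|^4=1+2/\beta$. Otherwise $\xi_\infty$ contains a non-zero multiple of $x$ as an independent summand, and $\E|\xi_\infty|^4=\infty$. By Fatou's lemma, the event $|\xi|^2<N/8$ contributes at least $w^2(1+2/\beta)/2-o(1)$ to $N^2\E\Theta(w|\xi|^2/N)$.

Next, consider the indices $j$ with $|u_j|^2\geq1/2N$. They carry at least half of $|u|^2$. For each of them, let $A_j$ be the event that $x_j$ is the only entry of modulus larger than $N$ and that $|\xi-x_ju_j|\leq2$. These events are disjoint, and $\P[A_j]\geq c/2N^3$ for large $N$ by Chebyshev's inequality. On $A_j$ we have $|\xi|^2\geq N^2|u_j|^2/4\geq N/8$, so convexity gives $\Theta(w|\xi|^2/N)\geq2N|u_j|^2\Theta(w/8)$. The event $|\xi|^2\geq N/8$ thus contributes at least $c\,\Theta(w/8)/2$.

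By Fatou's lemma, the lower limit of~\eqref{laplace} is at least
\[
\frac1{\sqrt{4\pi}}\int_0^\infty\Big[\frac{w^2}\beta+\frac c2\Theta(w/8)\Big]e^{-w}w^{-3/2}\,dw>\frac1{4\beta},
\]
which contradicts~\eqref{contra}.
\end{proof}

\section{Lyapunov exponents in the bulk}\label{sec:bulk}

Throughout this section we assume the hypotheses of theorem~\ref{thm:bulk}. We restrict $Y_n$ to a random subspace of dimension $K\approx\alpha N$. The smallest singular values of this restriction form an edge, to which section~\ref{sec:small} applies. We then show that, deep inside this edge, they reproduce the singular values of $Y_n$ itself.

\subsection{A single factor}

We need one external result: eigenvalue rigidity and the anisotropic law outside the spectrum, due to Knowles and Yin~\cite[sections 2 and 3]{KY}. The following weak special case is enough.

Let $\sqrt NX$ have $N$ columns and $N-1$ or $N$ rows. Let its entries be independent, standardised, real or complex, and have uniformly bounded moments of every order. Let $U$ be a deterministic $N\times K$ isometry with $K/N\to\alpha\in(0,1)$, and set $S=U^\dg X^\dg XU$. Let $\varrho$ be the Mar\v cenko--Pastur law on $I=[(1-\sqrt\alpha)^2,(1+\sqrt\alpha)^2]$. Fix a contour which encloses $I$ and has the origin outside. For deterministic vectors $w,w'$ of length at most one, the following holds with probability $1-O(N^{-10})$. The spectrum of $S$ lies within $o(1)$ of $I$, and along the contour
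\[
w^\dg(S-z)^{-1}w'=w^\dg w'\int\frac{\varrho(dy)}{y-z}+o(1).
\]
The same formula holds for $XUU^\dg X^\dg$ with $\alpha\varrho+(1-\alpha)\delta_0$ in place of $\varrho$. The error bounds are deterministic and uniform in $U$, $w$ and $w'$.

Let $P$ be the projection onto the range of $XU$. Contour integration gives, with the same probability, $\|S^{-1}\|\leq C$ and
\begin{equation}\label{iso}
w^\dg S^{-1}w'=\frac{w^\dg w'}{1-\alpha}+o(1),\quad w^\dg S^{-2}w'=\frac{w^\dg w'}{(1-\alpha)^3}+o(1),\quad w^\dg Pw=\alpha|w|^2+o(1).
\end{equation}

Fix $m$, and let $J$ consist of the last $m$ columns of the $K\times K$ identity matrix. In what follows, a subscript $j$ on a matrix denotes its $j$-th row. Given $\epsilon_N\to0$, we call $U$ \emph{regular} if
\[
\max_j\big||U_j|^2-\alpha\big|\leq\epsilon_N,\qquad\max_j|(UJ)_j|\leq\epsilon_N,\qquad\Big|\sum_j(UJ)_j\Big|\leq\epsilon_N\sqrt N .
\]

\begin{lemma}\label{lem:bulkone}
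Let $X=X_1$, let $H=J^\dg S^{-1}J$ (with $H=1$ if $S$ is singular), and let
\[
h_K:=\frac{N+\chi\alpha}{N-K+1-2/\beta}.
\]
If $\epsilon_N\to0$ sufficiently slowly, then the following holds.

(a) Uniformly in $U$, with probability $1-O(N^{-9})$ the matrix $XU$ has full rank and the isometry in its QR decomposition is regular.

(b) Uniformly in regular $U$, we have $\cE\big(H/h_K,(N-K)^{-1}\big)=o(1/N)$.
\end{lemma}

\begin{proof}
If $U'$ is the isometry in (a), then $U'U'^\dg=P$. Moreover, $U'JJ^\dg U'^\dg$ is the difference between $P$ and the corresponding projection for the first $K-m$ columns of $U$. Part (a) follows from~\eqref{iso}, applied to the coordinate vectors and to the constant unit vector.

For (b) we replace the rows of $X$ by Gaussian rows, one at a time. Let $\mathbf x/\sqrt N$ be the row being replaced, and let $S_0$ and $H_0$ be the matrices formed without it. The Sherman--Morrison formula reads
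\[
H=H_0-\frac{\eta^\dg\eta}{N(1+Q)},\qquad\eta=\mathbf xv,\quad Q=\frac{\mathbf xA\mathbf x^\dg}N,\quad v=US_0^{-1}J,\quad A=US_0^{-1}U^\dg .
\]
Let $\gamma=\alpha/(1-\alpha)$. By~\eqref{iso} and regularity, outside an event of probability $O(N^{-9})$ the other rows satisfy
\begin{gather*}
\|A\|\leq C,\qquad\max_j|A_{jj}-\gamma|=o(1),\qquad H_0=(1-\alpha)^{-1}+o(1),\\
v^\dg v=(1-\alpha)^{-3}+o(1),\qquad\max_j|v_j|=o(1),\qquad\sum_jv_j=o(\sqrt N).
\end{gather*}
The exceptional event is negligible because the test functions are bounded. We condition on the other rows and write $\mathcal D$ for the expectation over $\mathbf x$ minus the same expectation for a Gaussian row.

Let $\widetilde Q=Q-\tr A/N$ and $r=(1+\tr A/N)^{-1}=1-\alpha+o(1)$. In every $L^p$ we have $\eta=O(1)$ and $\widetilde Q=O(N^{-1/2})$. Since $Q\geq0$,
\begin{equation}\label{expand}
(1+Q)^{-1}=r-r^2\widetilde Q+r^3\widetilde Q^2+O(|\widetilde Q|^3).
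\end{equation}
Direct computation of the second and fourth moments gives $\mathcal D[\eta^\dg\eta]=0$ and
\[
\mathcal D[\eta^\dg\eta\,\widetilde Q]=\frac\chi N\sum_jA_{jj}v_j^\dg v_j=\frac{\chi\gamma}Nv^\dg v+o\Big(\frac1N\Big),\qquad
\mathcal D[\widetilde Q^2]=\frac\chi{N^2}\sum_jA_{jj}^2=\frac{\chi\gamma^2}N+o\Big(\frac1N\Big).
\]

We claim that, for either law of the row,
\begin{equation}\label{factor}
\E[\eta^\dg\eta\,\widetilde Q^2]=v^\dg v\,\E\widetilde Q^2+o(1/N).
\end{equation}
The $(a,b)$ entry of the difference equals $2\E[\bar\eta_a\widetilde Q]\,\E[\eta_b\widetilde Q]$ plus the joint cumulant of $\bar\eta_a,\eta_b,Q,Q$. The first part is $o(1/N)$, because
\[
\E[\eta\widetilde Q]=N^{-1}\E[x|x|^2]\sum_jA_{jj}v_j=o(N^{-1/2}).
\]
Here we used $\sum_j|v_j|=O(\sqrt N)$ to replace $A_{jj}$ by $\gamma$.

By the Leonov--Shiryaev formula for cumulants of products, the second part is a sum over connected partitions of the six entries of $\mathbf x$ involved, with no block of size one. Each block carries one summation index. Up to complex conjugations and column labels, the cumulant is therefore $N^{-2}$ times a bounded linear combination of
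\begin{gather*}
\sum_jv_jv_jA_{jj}^2,\qquad\sum_{j,k}v_jv_jA_{jk}A_{jk},\qquad\sum_{j,k}v_jv_kA_{jk}A_{jk},\\
\sum_{j,k}v_jA_{jj}A_{jk}v_k,\qquad\sum_{i,j,k}v_iA_{ij}A_{jk}v_k,\qquad\sum_{j,k}A_{jj}A_{jk}v_kv_k .
\end{gather*}
As $\|A\|$ and $\|v\|$ are bounded, the first five sums are $O(1)$ and the last is $O(\sqrt N)$. This proves~\eqref{factor}.

Inserting these estimates into~\eqref{expand}, we obtain
\[
\mathcal D\Big[\frac{\eta^\dg\eta}{1+Q}\Big]=\frac\chi N(r^3\gamma^2-r^2\gamma)\,v^\dg v+o\Big(\frac1N\Big)=-\frac{\chi\alpha}{N(1-\alpha)}+o\Big(\frac1N\Big).
\]
Now expand a test function $\phi(H)$ to second order around $H_0$. The remainder has mean $O(N^{-3})$. In the second-order term we may replace $(1+Q)^{-2}$ by $r^2$ at a cost $O(N^{-5/2})$. The fourth moments of $\eta$ differ from the Gaussian ones by $O(\sum_j|v_j|^4)=o(1)$, so this term contributes $o(N^{-2})$. Hence
\[
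\mathcal D[\phi(H)]=\frac{\chi\alpha}{N^2}\,\phi'(H_*)[H_*]+o(N^{-2}),\qquad H_*:=(1-\alpha)^{-1}\cdot1 .
\]

Let $H^\circ$ be the matrix $H$ for Gaussian entries. It is an inverse Wishart matrix with $N-K+m$ degrees of freedom and mean $N/(N-K+1-2/\beta)$, and it tends to $H_*$ in $L^2$. Summing over the $N$ rows therefore gives
\[
\E\phi(H)=\E\phi\big((1+\chi\alpha/N)H^\circ\big)+o(1/N),
\]
uniformly over $\phi$ with a fixed bound on the derivatives of orders $0,\ldots,3$. The matrix $(1+\chi\alpha/N)H^\circ/h_K$ has mean one, so (b) follows from~\eqref{gaussstep}.
\end{proof}

\subsection{Restriction to a random subspace}

Let $G$ now be an independent $N\times K$ Gaussian matrix, and let $d_i=\sigma_i/\sqrt N$. We set
\[
M_K:=G^\dg Y_n^\dg Y_nG/N=\sum_id_i^2g_i^\dg g_i,\qquad y_K:=\frac1{Kh_K^{n+1}},
\]
where the $g_i\in\F^K$ are Gaussian and independent of $d$. For fixed $j\in\mathbb Z$, the expansion $\psi(y)=\log y-1/2y+O(y^{-2})$ and the definition of $h_K$ give
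\begin{equation}\label{scale}
\frac{y_{l+j}}{y_l}\to e^{-\tau'j},\qquad\frac12\log(Ny_l)=n\mu_l+\frac12\log\frac{1-\alpha}\alpha-\frac{\tau'}{2\beta}-\frac{\chi\alpha\tau}2+o(1).
\end{equation}

\begin{proposition}\label{prop:restrict}
If $K/N\to\alpha$, then $M_K$ is invertible with probability tending to one. The sequence $(y_K/\Lambda_{K+1-i}(M_K))_{i\geq1}$, padded with zeros, converges in law in $\ell^1$ to $(a_i(\tau')^2)_{i\geq1}$.
\end{proposition}

\begin{proof}
We use~\eqref{QR} with $K$ columns. By lemma~\ref{lem:bulkone}(a), which also covers the Gaussian step $t=0$, each $U_t$ is regular and each $R_t$ is invertible with probability $1-O(N^{-9})$. Let
\[
\widehat R_t:=h_K^{-1/2}(J^\dg R_t^\dg J)^{-1},
\]
with $\widehat R_t=h_K^{-1/2}$ if $R_t$ is singular. Because $R_t$ is upper-triangular, $\widehat R_t^\dg\widehat R_t$ is the matrix $H/h_K$ formed from $X_t$ and $U_{t-1}$. For the same reason, when all $R_t$ are invertible,
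\[
J^\dg TJ=(\widehat R_n\cdots\widehat R_0)^\dg(\widehat R_n\cdots\widehat R_0),\qquad T:=h_K^{-n-1}M_K^{-1}.
\]
By lemma~\ref{lem:bulkone}(b), lemma~\ref{lem:diffusion} applies with $\delta_t=1/(N-K)$. Also $\widehat R_0\to1$. Hence the eigenvalues of $J^\dg TJ$ converge in law to those of $B_{\tau'}^\dg B_{\tau'}$.

The law of $T$ is invariant under unitary conjugation. The same limit therefore holds for $G'^\dg TG'/K$, where $G'$ is an independent $K\times m$ Gaussian matrix. Apply the $\ell^1$ form of lemma~\ref{lem:recover} to the eigenvalues of $T/K$.
\end{proof}

\subsection{Microscopic limit}

Before comparing $M_K$ with $Y_n$, we must exclude large clusters of singular values of $Y_n$.

\begin{lemma}\label{lem:cluster}
If $l/N\to\alpha$, then $\log(d_l^2/y_l)$ and $L_l:=\sum_i\min\{d_i^2/d_l^2,\,d_l^2/d_i^2\}$ are tight.
\end{lemma}

\begin{proof}
Let $f(u)=u/(1+u)$, let $j$ be a positive integer, and let $K=l+j$. For $y>0$ set
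\[
c(y):=\sum_if(d_i^2/y),\qquad w(y):=\sum_i\frac{d_i^2y}{(d_i^2+y)^2},\qquad\cN(y):=jy\tr(jy+M_K)^{-1}.
\]
Term-by-term comparison gives
\begin{equation}\label{cw}
\min\{c(y/2)-c(y),\,c(y)-c(2y)\}\geq\tfrac12w(y),\qquad\big|\#\{i:d_i^2>y\}-c(y)\big|\leq2w(y).
\end{equation}

\emph{(i) Size of $\cN$.} Fix $u>0$. By proposition~\ref{prop:restrict} and~\eqref{scale}, $\cN(uy_l)$ converges in law to $\sum_if(uje^{\tau'j}a_i^2)$, where $a=a(\tau')$. We claim that this sum, divided by $j$, tends to one in probability as $j\to\infty$. By~\eqref{deep}, the terms with $i\geq(1+\epsilon)j$ have a sum tending to zero. For $k=\lfloor(1-\epsilon)j\rfloor$ we have $ja_k^2\geq\sum_{i\geq k}a_i^2-\sum_{i\geq j}a_i^2$, so~\eqref{deep} gives $je^{\tau'j}a_k^2\to\infty$. The first $k$ terms thus tend to one uniformly, which proves the claim.

\emph{(ii) Relation between $\cN$ and $c$.} We condition on $d$ and remove one row at a time, as in~\cite{SB}. With $M^{(i)}=M_K-d_i^2g_i^\dg g_i$, the Sherman--Morrison formula gives
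\[
K-\cN(y)=\sum_if(r_id_i^2/y),\qquad r_i:=y\,g_i(jy+M^{(i)})^{-1}g_i^\dg .
\]
Given $M^{(i)}$, the variable $jr_i$ is a Gaussian quadratic form with eigenvalues in $[0,1]$. By interlacing, their sum $\cN_i$ lies in $[\cN,\cN+1]$. Thus $r_i$ has conditional mean $\cN_i/j$. By concavity of the logarithm, its conditional Laplace transform at $t$ is at most $(1+2t/\beta j)^{-\beta\cN_i/2}$. Integrating over $t$ bounds the conditional mean of $1/r_i$ by $j/(\cN_i-2)$ when $\cN_i>2$.

Let $\delta\leq1/6$ and $j\geq2/\delta$, and let $\Omega=\{|\cN(y)/j-1|\leq\delta\}$. This event is contained in $\{|\cN_i/j-1|\leq2\delta\}$, which depends only on $M^{(i)}$. On the latter event the conditional mean of $r_i+1/r_i$ is at most $2+C\delta$. By the Cauchy--Schwarz inequality, the conditional mean of $|r_i-1/r_i|$ is then at most $C\sqrt\delta$. Since $|f(ru)-f(u)|\leq|r-1/r|\,u/(1+u)^2$, we obtain
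\[
\E\big[\,|K-\cN(y)-c(y)|\,1_\Omega\,\big|\,d\,\big]\leq C\sqrt\delta\,w(y).
\]
By~\eqref{cw} and Markov's inequality, outside an event of probability $\P[\Omega^c]+C\sqrt\delta$ we have
\[
c(2y)\leq K-\cN(y)\leq c(y/2)\qquad\text{and}\qquad|K-\cN(y)-l|\leq j .
\]

\emph{(iii) Conclusion.} Given $\epsilon>0$, choose $\delta$ small and then $j$ large according to step (i). This choice depends only on $\epsilon$, $\beta$ and $\tau'$. Apply step (ii) at $y=2y_l$ and at $y=y_l/4$. For large $N$, with probability at least $1-\epsilon$,
\[
l-j\leq c(y_l)\leq c(y_l/2)\leq l+j .
\]
By~\eqref{cw}, this implies $w(y_l)\leq4j$ and $|\#\{i:d_i^2>y_l\}-l|\leq9j$.

The same statements hold with $l\pm10j$ in place of $l$. Thus $y_{l+10j}<d_l^2\leq y_{l-10j}$ with probability at least $1-2\epsilon$, and $\log(d_l^2/y_l)$ is tight by~\eqref{scale}. Finally, $L_l\leq4w(y_l)\max\{d_l^2/y_l,\,y_l/d_l^2\}$.
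\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:bulk}]
Fix $i\in\mathbb Z$, and let $p=l+i$ and $K=l+j$ with $j$ large. We compare $\Lambda_p(M_K)$ with $jd_p^2$, conditionally on $d$.

By the min-max principle, $\Lambda_p(M_K)$ is at most the largest eigenvalue of the compression of $M_K$ to the common kernel of $g_1,\ldots,g_{p-1}$. This compression has the form~\eqref{Gamma} with $m=j-i+1$ and the sequence $d_p,d_{p+1},\ldots$ Lemma~\ref{lem:proj}(a) gives
\[
\Lambda_p(M_K)\leq jd_p^2\big(1+L_p\,\OP(j^{-1/2})\big).
\]

For the opposite bound, keep only the first $p$ terms of $M_K$. Let $G_p$ have rows $g_1,\ldots,g_p$, and let $D_p=\diag(d_1,\ldots,d_p)$. Then
\[
1/\Lambda_p(M_K)\leq\big\|D_p^{-1}(G_pG_p^\dg)^{-1}D_p^{-1}\big\| .
\]
Each $2\times2$ principal submatrix of $(G_pG_p^\dg)^{-1}$ is an inverse Wishart matrix with $j-i+2$ degrees of freedom. The entries of $\Delta:=j(G_pG_p^\dg)^{-1}-1$ therefore have second moments $O(1/j)$, and $\|D_p^{-1}\Delta D_p^{-1}\|_{\rm HS}$ has mean at most $Cj^{-1/2}L_p/d_p^2$. Hence
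\[
1/\Lambda_p(M_K)\leq(jd_p^2)^{-1}\big(1+L_p\,\OP(j^{-1/2})\big).
\]

Both error terms are uniform in $N$, and $L_p$ is tight by lemma~\ref{lem:cluster}. For every $\epsilon>0$ we thus have
\[
\lim_{j\to\infty}\limsup_{N\to\infty}\P\bigg[\Big|\log\frac{d_{l+i}^2}{y_l}-\log\frac{\Lambda_{l+i}(M_{l+j})}{jy_l}\Big|>\epsilon\bigg]=0 .
\]
By proposition~\ref{prop:restrict} and~\eqref{scale}, the second logarithm converges in law to
\[
-2\log a_{j+1-i}(\tau')-\log j-\tau'j,
\]
jointly for finitely many $i$. The approximation principle shows that these variables have a limit as $j\to\infty$, and that $(\log(d_{l+i}^2/y_l))_i$ has the same limit. Since
\[
n\lambda_{l+i}=\tfrac12\log(Ny_l)+\tfrac12\log(d_{l+i}^2/y_l),
\]
the second formula in~\eqref{scale} gives the centring in the theorem and the limit~\eqref{bulklimit}.
\end{proof}

\section{Summary, discussion and open problems}\label{sec:discuss}

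We have shown that, for the leading exponents, the Gaussian fluctuations and phase densities of~\cite{Ipsen} do not rely on exact solvability. They hold for general independent entries when the dimension grows and~\eqref{hyp} is satisfied. The three phase densities all come from a uniform point on the unit sphere of $\F$. In the critical regime, the singular values and eigenvalues at the edge are described by the single operator~\eqref{operator}, and proposition~\ref{prop:tail} determines exactly which fixed laws lead to this limit.

In the bulk the fluctuations are universal, but their location is not. For random signs we have $\chi=-2$, so the logarithmic singular values move up by $\alpha\tau$ relative to the real Ginibre product. This is $2\alpha(1-\alpha)$ times the spacing $\tau'/2$.

Several cases are not covered. Theorem~\ref{thm:bulk} concerns singular values only, and it assumes all moments and $\beta\in\{1,2\}$. Bulk universality of the eigenvalues would seem to require a version of lemma~\ref{lem:corner} for corners of size proportional to $N$. Our arguments also say nothing about $1\ll n\ll N$, where the number of relevant singular values at the edge diverges, or about the hard edge.

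Finally, extrapolating the shift $\chi\alpha\tau/2$ to $\alpha\asymp1/N$ suggests that the fourth cumulant becomes visible in theorem~\ref{thm:edge}(ii) at $n\asymp N^3$. We therefore expect that the range $n=o(N^3)$ cannot be extended without changing the centring, but we have not proved this.

\end{document}
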